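# Modular symbols in the 2-power tower and the Iwasawa main conjecture over abelian fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the integral cyclotomic Iwasawa main conjecture for weight two newforms of arbitrary nebentypus, at good ordinary primes $p\ge5$ with large Galois image. At such primes this gives Mazur's main conjecture for a rational elliptic curve over every abelian field unramified at $p$. It also gives the $p$-part of the Birch–Swinnerton-Dyer formula over these fields in analytic rank at most one, and the $p$-part of the equivariant Tamagawa number conjecture in rank zero. The new input is a simultaneous non-vanishing theorem modulo $p$ for twists of $2$-power conductor.

## 1. Introduction

Fix an odd prime $p$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. The words *integral* and *unit* refer to the $p$-adic valuation, and $a\sim b$ means that $a$ is a unit times $b$. Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$. Let $\mathbb Q_\infty$ be the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$, with group $\Gamma$, and put $\Lambda=\mathcal O[[\Gamma]]$.

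A *newform* $f=\sum a_nq^n$ is a cuspidal newform of weight $2$, level $N_f$ and arbitrary nebentypus $\varepsilon$. We write $V_f$ for its cohomological Galois representation and $\bar\rho_f$ for the reduction. For a Dirichlet character $\theta$, the newform attached to $f\otimes\theta$ is denoted $f_\theta$. If $p\nmid N_f$ and $a_p$ is a unit, then $f$ has a $p$-adic $L$-function $L_p(f)\in\Lambda$ and a dual Selmer group $X(f)$ over $\mathbb Q_\infty$; see §§3–4. The main conjecture asserts that $\operatorname{char}_\Lambda X(f)=(L_p(f))$.

### Previous results

Assume that the Galois image is large. Kato [Ka] proved that $\operatorname{char}X(f)$ divides $L_p(f)$. The known proofs of equality require trivial nebentypus:

- Skinner and Urban [SU] proved it under a ramification hypothesis.
- Wan [Wan] removed that hypothesis up to powers of $p$. His integral statement is conditional on a comparison of periods under base change.
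- Burungale, Castella and Skinner [BCS] avoided that comparison, using Beilinson–Flach elements and the vanishing of an anticyclotomic $\mu$-invariant. Xu [Xu] extended their method to even weight.

The non-ordinary theorems of [BSTW], [FW] and [CLW] also concern forms on $\Gamma_0(N)$. Cases of the period comparison are known in degree a power of $2$ [TU, LX].

Fouquet [Fo] showed that the main conjecture spreads from one modular point to a whole universal deformation space. His theorem needs a starting point, which he takes from the theory for $\Gamma_0(N)$.

The restriction on the nebentypus excludes the twist of an elliptic curve $E$ by a character of order greater than $2$. For an abelian field $K$ with $L(E/K,1)\neq0$, Bullach and Burns [BB] prove one inclusion in the equivariant Tamagawa number conjecture. They obtain equality when $K/\mathbb Q$ is a $p$-extension and $p$ is good ordinary. The recently announced Birch–Swinnerton-Dyer formula in rank at most one [OA] concerns elliptic curves over $\mathbb Q$.

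### New results

**Theorem A.** *Let $p\ge5$ and let $f$ be a newform of arbitrary nebentypus, with $p\nmid N_f$ and $a_p$ a unit. Assume:*

(Im) *in some basis of a stable lattice of $V_f$, the image of $G_{\mathbb Q}$ contains $\mathrm{SL}_2(\mathbb Z_p)$.*

*Then $\operatorname{char}_\Lambda X(f)=(L_p(f))$ in $\Lambda$.*

Up to powers of $p$, this follows from the theorems of Kato and Wan by base change. The difficulty is the exact power of $p$, which all the applications below require. Our proof does not use Beilinson–Flach elements, so it is new for trivial nebentypus as well.

The main tool is the following theorem. The normalized value $L^{\rm alg}(f,\chi)$ is defined in (1) below. Call a set of positive integers *large* if every infinite arithmetic progression contains an infinite arithmetic progression lying in the set. A finite intersection of large sets is large, and a large set has positive lower density.

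**Theorem B.** *Let $p$ be odd and let $f$ be a newform, of any level, with $\bar\rho_f$ absolutely irreducible. The set of $n$ such that $L^{\rm alg}(f,\chi)$ is a unit for every primitive character $\chi$ modulo $2^n$ is large. In particular, for any finite set of such newforms, infinitely many $n$ have this property for all of them at once.*

Non-vanishing modulo $p$ of Dirichlet twists was studied in [AS], [KS] and [LS], one form at a time. We need the simultaneous statement.

**Theorem C.** *Let $E/\mathbb Q$ be an elliptic curve with newform $f$. Let $p\ge5$ be a good ordinary prime such that $G_{\mathbb Q}\to\operatorname{Aut}E[p]$ is surjective. Let $K$ be an abelian number field with group $G$.*

1. *If $p$ is unramified in $K$, the dual of $\mathrm{Sel}_{p^\infty}(E/K\mathbb Q_\infty)$ has characteristic ideal generated by $\prod_{\theta\in\widehat G}L_p(f_\theta)$.*
2. *If $p$ is unramified in $K$ and $\operatorname{ord}_{s=1}L(E/K,s)\le1$, the $p$-part of the Birch–Swinnerton-Dyer formula holds for $E/K$.*
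3. *If the ramification index of $p$ in $K$ is a power of $p$ (possibly $1$) and $L(E/K,1)\ne0$, the equivariant Tamagawa number conjecture holds for $(h^1(E/K)(1),\mathbb Z_p[G])$.*

For a curve without complex multiplication, surjectivity fails for only finitely many $p$.

**Corollary D.** *Let $f$ be as in Theorem A and let $\bar\rho$ be the reduction of $V_f(1)$. Suppose that $\bar\rho$ and a tame level satisfy the local hypotheses of [Fo, Theorem 1.7]. Then the universal Iwasawa main conjecture holds over the corresponding Hecke algebra. Hence Kato's main conjecture over $\mathbb Q_\infty$ holds at each of its modular points, of any weight at least $2$ and any reduction type at $p$.*

We do not treat supersingular residual representations, or twists that are tamely ramified at $p$. Wan's theorem is not available in those cases.

## 2. Proof of Theorem B

For $x\in\mathbb P^1(\mathbb Q)$ put
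$$\lambda(x)=2\pi i\int_{i\infty}^xf(z)\,dz,\qquad \lambda^\pm(x)=\tfrac12\bigl(\lambda(x)\pm\lambda(-x)\bigr).$$
The canonical periods $\Omega_f^\pm$ are defined, up to units, by requiring that $\lambda^\pm/\Omega_f^\pm$ take values in $\mathcal O$, with at least one value a unit. For $\chi$ primitive modulo $m$, of sign $\pm$, put $L(f,\chi,s)=\sum\chi(n)a_nn^{-s}$. Birch's formula reads
$$L^{\rm alg}(f,\chi):=\frac{\tau(\bar\chi)L(f,\chi,1)}{\Omega_f^\pm}=\sum_{a\bmod m}\bar\chi(a)\frac{\lambda^\pm(a/m)}{\Omega_f^\pm}.\tag{1}$$
In particular this number is integral.

Let $k$ be the residue field of $\mathcal O$. A *symbol of level $D$* is a function $\psi:\mathbb P^1(\mathbb Q)\to k$ with $\psi(\infty)=0$ and
$$\psi(\gamma x)-\psi(\gamma y)=\psi(x)-\psi(y)\qquad(\gamma\in\Gamma(D)).$$
We also evaluate $\psi$ on nonzero vectors, by $\psi(a,c)=\psi(a/c)$. If $\gamma\in\Gamma(D)$ fixes a cusp, then $\psi\circ\gamma=\psi$. Lower unipotent matrices therefore give
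$$\psi(a,c)=\psi(a,c')\quad\text{if }c\equiv c'\pmod{Da}.\tag{2}$$
Primitive integer vectors that are congruent modulo $D$ are $\Gamma(D)$-equivalent. Thus $\Gamma(D)\infty$ consists of the cusps $a/c$ with $(a,c)$ primitive and congruent to $(1,0)$ modulo $D$.

### 2.1. Two lemmas on symbols

The first lemma is the main new step. Its use of Dirichlet's theorem is modelled on the solution of the congruence subgroup problem for $\mathrm{SL}_2$ [Me, Se].

**Lemma 1.** *Let $D$ be even, $\psi$ a symbol of level $D$, and $u$ prime to $D$. Let $n_1\geq0$ and $t\ge1$. Suppose that*
$$\psi(y/2^n)=0\quad\text{for all }y\equiv u\ (\mathrm{mod}\ D)\text{ and all }n\in n_1+t\mathbb Z_{\ge0}.$$
*Then $\psi(x/2^{tD})=\psi(x)$ for every $x\in\Gamma(D)\infty$.*

*Proof.* We first restate the hypothesis.

$(*)$ Let $v,w\in\mathbb Z^2$. Suppose that $v\equiv(1,0)$ modulo $D$, that the first coordinate of $w$ is $u$ modulo $D$, and that $\det(v,w)=2^n$ with $n\in n_1+t\mathbb Z_{\ge0}$. Then $\psi(v)=\psi(w)$.

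Indeed, $v$ is primitive, because its first coordinate is odd and the determinant is a power of $2$. Choose $\gamma\in\Gamma(D)$ with first column $v$. Then $\gamma^{-1}w=(y,2^n)$ with $y\equiv u$, so $\psi(w)-\psi(v)=\psi(y/2^n)=0$.

Now write $x=a/c$ with $(a,c)$ primitive and congruent to $(1,0)$ modulo $D$. Put
$$s(j)=\psi(a,2^{tj}c)\qquad(j\ge0).$$
We must show that $s(D)=s(0)$. Choose $P\ge1$ with $a\mid2^P-1$. Since $D\mid c$, equation (2) shows that $s$ has period $P$.

By the Chinese remainder theorem there is an integer $b$ with
$$bc\equiv-2^{n_1}\pmod a,\qquad b\equiv u\pmod D,\qquad \gcd(b,P)=1.$$
The first two conditions already make $b$ prime to $aD$, so the third is compatible with them. Define $d$ by $ad-bc=2^{n_1}$. For $r\in D\mathbb Z$ put $(a',c')=(a+rb,c+rd)$. Apply $(*)$ twice with $w=(b,2^{tj}d)$. This gives
$$s(j)=\psi(b,2^{tj}d)=\psi(a',2^{tj}c')\qquad(j\ge0).$$
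If $a'$ is prime, then (2) and Fermat's little theorem show that $s$ also has period $a'-1$.

By Dirichlet's theorem, choose a prime $a'$ such that
$$a'\equiv a\pmod b,\qquad a'\equiv1+D\pmod{D^2},$$
and $a'\equiv-1\pmod q$ for each prime $q\mid P$ not dividing $D$. The moduli are pairwise coprime and the residues are invertible. We have $a'\equiv a\pmod{Db}$, so $a'$ has the form above.

At a prime dividing $D$, the numbers $a'-1$ and $D$ have the same valuation. Any other prime dividing $P$ is odd and does not divide $a'-1$. Hence $\gcd(P,a'-1)$ divides $D$, and $s$ has period $D$. ∎

For a $1$-periodic function $\psi$ and a prime $q$, put
$$T_q\psi(x)=\psi(qx)+\sum_{b\bmod q}\psi\Bigl(\frac{x+b}q\Bigr).$$

**Lemma 2.** *Assume that $\bar\rho_f$ is absolutely irreducible and $N_f\mid D$. Let $\psi$ be a $1$-periodic symbol of level $D$ with $T_q\psi=a_q\psi$ for all primes $q\equiv1\pmod D$. If $\psi$ vanishes on $\Gamma(D)\infty$, then $\psi=0$.*

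*Proof.* For $\gamma\in\Gamma(D)$ we have $\psi(\gamma x)-\psi(x)=\psi(\gamma\infty)=0$. So the value of $\psi$ on a primitive vector $(a,c)$ depends only on its class modulo $D$.

Let $q\equiv1\pmod D$, and choose the representatives $b$ in $T_q$ divisible by $D$. The vectors $(qa,c)$ and $(a+bc,qc)$ are congruent to $(a,c)$. Each is primitive or $q$ times a primitive vector. Hence $T_q\psi=(q+1)\psi$.

If $\psi\ne0$, then $a_q=q+1$ in $k$ for all these $q$. By Chebotarev's theorem, $\bar\rho_f(G_{\mathbb Q(\mu_{Dp})})$ is a normal unipotent subgroup of the image. It is trivial by irreducibility. So $\bar\rho_f$ has abelian image, contradicting absolute irreducibility. ∎

### 2.2. Additive twists

Let $f$ be as in Theorem B. Fix a sign, and let $\phi\neq0$ be the reduction of $\lambda^\pm/\Omega_f^\pm$. It is $1$-periodic, it satisfies the defining identity of a symbol for all $\gamma\in\Gamma_1(N_f)$, and
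$$a_q\phi(x)=\varepsilon(q)\phi(qx)+\sum_{b\bmod q}\phi\Bigl(\frac{x+b}q\Bigr)\tag{3}$$
for every prime $q$. Here $\varepsilon(q)=0$ if $q\mid N_f$.

Assume that $\mu_4\subset k$, and let $2^e$ be the exact power of $2$ dividing $|k^\times|$. Put $D=4^eN_f$. For $\zeta\in k^\times$ of exact order $2^e$, define
$$\phi_\zeta(x)=\sum_{b\bmod2^e}\zeta^b\phi(x+b/2^e).$$
Translation by $b/2^e$ conjugates $\Gamma(D)$ into $\Gamma_1(N_f)$, and it commutes with $T_q$ for $q\equiv1\pmod D$. So $\phi_\zeta$ is a $1$-periodic symbol of level $D$, with $T_q\phi_\zeta=a_q\phi_\zeta$ for these $q$. Moreover
$$\phi_\zeta(x+2^{-e})=\zeta^{-1}\phi_\zeta(x).\tag{4}$$

**Lemma 3.** *Some $\phi_\zeta$ is nonzero.*

*Proof.* This is a form of Ihara's lemma. We have $\sum_\zeta\phi_\zeta(x)=2^{e-1}(\phi(x)-\phi(x+\tfrac12))$. If every $\phi_\zeta$ vanishes, then (3) for $q=2$ becomes
$$2\phi(x/2)=a_2\phi(x)-\varepsilon(2)\phi(2x).$$
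The functions $\phi(x/2^j)$, $j\geq 0$, therefore lie in a finite set. Hence $\phi(2^mx)=\phi(x)$ for some $m\ge1$.

The function $\phi$ is invariant under $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N_f&1\end{smallmatrix}\right)$. By conjugation it is invariant under $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N_fb&1\end{smallmatrix}\right)$ for all $b\in\mathbb Z[1/2]$. These matrices generate a subgroup of finite index in $\mathrm{SL}_2(\mathbb Z[1/2])$ [Va], and every such subgroup is a congruence subgroup [Me, Se]. So $\phi$ vanishes on $\Gamma(D')\infty$ for some multiple $D'$ of $N_f$. Lemma 2 gives $\phi=0$, a contradiction. ∎

Fix $\zeta_0$ with $\psi:=\phi_{\zeta_0}\ne0$. For $u\in(\mathbb Z/D)^\times$, put
$$S_u=\{n:\ \psi(y/2^n)\ne0\text{ for some }y\equiv u\ (\mathrm{mod}\ D)\}.$$

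**Lemma 4.** *Each $S_u$ is large.*

*Proof.* Suppose that $S_u$ misses a progression $n_1+t\mathbb Z_{\ge0}$. Let $x\in\Gamma(D)\infty$. Then $x+2^{tD-e}$ also lies in $\Gamma(D)\infty$. Lemma 1 and (4) give
$$\psi(x)=\psi(x+2^{tD-e})=\psi(x/2^{tD}+2^{-e})=\zeta_0^{-1}\psi(x/2^{tD})=\zeta_0^{-1}\psi(x).$$
Thus $\psi$ vanishes on $\Gamma(D)\infty$, contradicting Lemma 2.

So every progression, say of difference $t$, contains arbitrarily large elements $n$ of $S_u$. Take one for which $2^n$ is divisible by the $2$-part of $D$, and let $y$ witness that $n\in S_u$. Choose $m\geq1$ with $2^m\equiv1$ modulo the odd part of $Dy$. Then $2^{n+jtm}\equiv2^n\pmod{Dy}$ for all $j\ge0$. By (2), every $n+jtm$ lies in $S_u$. ∎

### 2.3. Conclusion

We use Washington's trace argument [Wa]. Let $n\ge2e$ lie in the large set $\bigcap_uS_u$. Let $\chi$ be primitive modulo $2^n$, of the chosen sign. We identify $2$-power roots of unity with their reductions. Suppose that
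$$\sum_{a\bmod 2^n}\chi(a)\phi(a/2^n)=0.\tag{5}$$

The degree $[k(\chi):k]$ is a power of $2$. Since $\mu_4\subset k$, a $2$-power root of unity outside $k$ has trace zero to $k$. Primitivity shows that $\chi(a)\in k^\times$ exactly when $a\equiv\pm1\pmod{2^{n-e}}$. It also shows that $\chi(1+2^{n-e}b)=\zeta^b$ for some $\zeta$ of exact order $2^e$.

For $y$ odd, multiply (5) by $\chi(y)^{-1}$ and take the trace to $k$. The terms $a$ and $-a$ contribute equally, so
$$0=\sum_{b\bmod2^e}\zeta^b\phi\Bigl(\frac y{2^n}+\frac{yb}{2^e}\Bigr)=\phi_{\zeta^{1/y}}(y/2^n).$$
Choose $u\in(\mathbb Z/D)^\times$ with $\zeta^{1/u}=\zeta_0$. Then $\psi(y/2^n)=0$ for all $y\equiv u\pmod D$, contradicting $n\in S_u$.

So (5) fails for every such $\chi$. By (1), intersecting the large sets obtained for the two signs proves Theorem B. ∎

## 3. Periods and $p$-adic $L$-functions of twists

We shall use the following observation.

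$(\dagger)$ Let $\ell$ be an odd prime and let $Q\in\mathcal O[X]$ have constant term $1$. If $n$ is sufficiently large, then $Q(\chi(\ell))$ is a unit for every primitive $\chi$ modulo $2^n$.

Indeed, the order of $\chi(\ell)$ tends to infinity with $n$, and the reduction of $Q$ has finitely many roots. Recall also that the Gauss sum of a primitive character of conductor prime to $p$ is a unit.

**Lemma 5.** *If $\bar\rho_f$ is absolutely irreducible and $\theta$ has conductor prime to $p$, then $\Omega^\pm_{f_\theta}\sim\Omega_f^{\pm\theta(-1)}$.*

*Proof.* By Theorem B there are characters $\chi$ of sign $\pm$ and arbitrarily large conductor $2^n$ with $L(f_\theta,\chi,1)\sim\Omega^\pm_{f_\theta}$. The values $L(f_\theta,\chi,1)$ and $L(f,\theta\chi,1)$ differ by Euler factors at the odd primes dividing the conductor of $\theta$. These factors are units by $(\dagger)$. So (1) shows that $\Omega^\pm_{f_\theta}/\Omega_f^{\pm\theta(-1)}$ is integral. Exchanging $f$ and $f_\theta$ shows that its inverse is integral. ∎

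Suppose that $p\nmid N_f$ and that $a_p$ is a unit. Let $\alpha$ be the unit root of $X^2-a_pX+\varepsilon(p)p$. The element $L_p(f)\in\Lambda$ of [MTT] satisfies
$$\xi(L_p(f))=\alpha^{-m}\tau(\xi)\frac{L(f,\bar\xi,1)}{\Omega_f^+}\tag{6}$$
for characters $\xi$ of $\Gamma$ of conductor $p^m>1$. At the trivial character,
$$\mathbf 1(L_p(f))=(1-\alpha^{-1})(1-\varepsilon(p)\alpha^{-1})\frac{L(f,1)}{\Omega_f^+}.\tag{7}$$
It is nonzero by [Ro].

**Proposition 6.** *Assume also that $\bar\rho_f$ is absolutely irreducible. For $n$ in a large set, $L_p(f_\chi)\in\Lambda^\times$ for every even primitive character $\chi$ modulo $2^n$.*

*Proof.* For $n$ sufficiently large, $V_f\otimes\chi$ has no inertia invariants at $2$, so $L(f_\chi,s)=L(f,\chi,s)$. By (7) and Lemma 5,
$$\mathbf 1(L_p(f_\chi))\sim(1-\bar\chi(p)\alpha^{-1})(1-\chi(p)\varepsilon(p)\alpha^{-1})L^{\rm alg}(f,\chi).$$
Now apply $(\dagger)$ and Theorem B. ∎

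## 4. The theorems of Kato and Wan

From now on $f$ and $p$ are as in Theorem A. Since $\mathrm{SL}_2(\mathbb Z_p)$ is topologically perfect, (Im) persists over every solvable extension of $\mathbb Q$. In particular, every twist $f_\theta$ with $\theta$ of conductor prime to $p$ satisfies the hypotheses of Theorem A.

Let $T$ be a stable lattice in $V_f(1)$, and put $A=V_f(1)/T$. At $p$ there is an exact sequence $0\to A^+\to A\to A^-\to0$, with $A^-$ unramified of corank one. Frobenius acts on $A^-$ by a scalar that is not a root of unity, because $|\alpha|=\sqrt p$. For an algebraic extension $J/\mathbb Q_\infty$, put
$$\mathrm{Sel}(J,A)=\ker\Bigl(H^1(J,A)\to\prod_{w\nmid p}H^1(J_w,A)\times\prod_{w\mid p}H^1(I_w,A^-)\Bigr).$$
Let $X(f/J)$ be its Pontryagin dual with the contragredient action, and let $X(f)=X(f/\mathbb Q_\infty)$. The same definition applies to ordinary Hilbert newforms.

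### 4.1. Kato's divisibility

**Theorem K** ([Ka, Theorem 17.4]). *The module $X(f)$ is $\Lambda$-torsion, and $\operatorname{char}X(f)$ divides $L_p(f)$.*

Kato normalizes periods by a lattice and a differential that is "good" for it. We recall why this agrees with our normalization. Let $\mathcal H$ be the ordinary part of $H^1(X_1(N_f),\mathcal O)$. The connected–étale sequence of the Jacobian identifies the ramified quotient of $\mathcal H$, after a Tate twist and an unramified extension of scalars, with the ordinary cusp forms having integral $q$-expansion. This quotient splits off as a Hecke module, because inertia acts on the two pieces by characters that are distinct modulo $p$. So $f$ is good for the lattice $\mathcal H[f]$. Since $\bar\rho_f$ is irreducible, Betti bases of this lattice give the periods $\Omega_f^\pm$. By Lemma 5, replacing $f$ by its complex conjugate does not change these periods.

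### 4.2. Wan's divisibility

Let $F$ be a totally real field in which $p$ is unramified. Let $g$ be a Hilbert newform over $F$ of parallel weight $2$, trivial central character and level $\mathfrak n$ prime to $p$, ordinary at all primes above $p$.

Let $g^0$ be the ordinary stabilization of $g$. Let $g^*$ be the Atkin–Lehner transform, at level $\mathfrak np$, of the complex conjugate of $g^0$. Put $\ell_g(h)=\langle h,g^*\rangle_{\mathfrak np}$, where the Petersson product on $\Gamma_0(\mathfrak np)$ is not divided by the volume. The canonical period is
$$\Omega_g=\ell_g(g^0)/\eta_g,$$
where $\eta_g$ is the congruence number of $g^0$.

The coefficient of $g^0$ in a form $h$ is $\ell_g(h)/\ell_g(g^0)$. Thus the duality between the Hecke algebra and $q$-expansions gives
$$\Omega_g\,\mathcal O=\ell_g\bigl(S_2(\Gamma_0(\mathfrak np),\mathcal O)\bigr).\tag{8}$$

For a CM quadratic extension $M/F$, let $M_\infty$ be the compositum of $M\mathbb Q_\infty$ with the anticyclotomic $\mathbb Z_p^{[F:\mathbb Q]}$-extension. Put $\Lambda_M=\mathcal O[[\operatorname{Gal}(M_\infty/M)]]$.

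**Theorem W** ([Wan, Theorems 3 and 82]). *Suppose that $p\ge5$ and that $[F:\mathbb Q]$ is even. Suppose that $M/F$ is ramified at some finite prime and split at all primes dividing $p\mathfrak n\operatorname{disc}(F)$. Assume:*

- (H1) *$\bar\rho_g$ is absolutely irreducible on $G_{M(\mu_p)}$;*
- (H2) *$\bar\rho_g$ has a minimal modular lift;*
- (H3) *there is no prime $v$ with $\mathrm Nv\equiv-1\pmod p$ at which $\bar\rho_g$ is absolutely irreducible but becomes absolutely reducible on inertia.*

*Then there is an element $L_p(g/M)\in\Lambda_M$ with the following properties.*

(a) *It divides $\operatorname{char}_{\Lambda_M}X(g/M_\infty)$.*

(b) *For characters $\xi$ of $\Gamma$ of sufficiently large finite order,*
$$\xi(L_p(g/M))\sim C(M/F,\xi)\,\frac{L(g/M,\bar\xi,1)}{\Omega_g},$$
*where $C(M/F,\xi)\ne0$ does not depend on $g$.*

Wan works with the Hida family through $g$. See [BCS, §§2–3] for the specialization to weight two, which is applied there with $F$ quadratic. We use the interpolation formula only in the weak form (b), so the value of $C(M/F,\xi)$ plays no role. The additional exception for $p=5$ in Wan's hypotheses requires $[F(\mu_5):F]=2$, which cannot happen when $5$ is unramified in $F$.

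### 4.3. Three lemmas

**Lemma 7.** *Let $\chi$ be a totally even quadratic character of $F$, ramified exactly at the primes above $2$. Suppose that the newform $g_\chi$ attached to $g\otimes\chi$ has trivial Euler factors at these primes. Then $\Omega_{g_\chi}/\Omega_g$ is integral.*

*Proof.* Let $R$ be the operator that multiplies the Fourier coefficient at $\mathfrak a$ by $\chi(\mathfrak a)$. It preserves integral $q$-expansions. Since $\chi$ is quadratic, $R$ is self-adjoint for the Petersson product. It sends forms of $\Gamma_0$-level to forms of $\Gamma_0$-level, changing the level only above $2$.

The hypothesis on Euler factors gives $Rg=g_\chi$, and hence $Rg^0=g_\chi^0$. The Atkin–Lehner operators away from $p$ act on $g$ and $g_\chi$ by signs. Those at $p$ commute with $R$ up to sign. Therefore $g_\chi^*=\pm Rg^*$.

Let $\mathfrak n'$ be the level of $g_\chi$. It is divisible by every prime above $2$. Put $\mathfrak n''=2^j\mathfrak n'$ with $j$ large. The index of $\Gamma_0(\mathfrak n''p)$ in $\Gamma_0(\mathfrak n'p)$ is then a power of $2$. For $h\in S_2(\Gamma_0(\mathfrak n'p),\mathcal O)$ we obtain
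$$\ell_{g_\chi}(h)\sim\langle h,Rg^*\rangle_{\mathfrak n''p}=\langle Rh,g^*\rangle_{\mathfrak n''p}=\ell_g\bigl(\operatorname{Tr}^{\mathfrak n''p}_{\mathfrak np}Rh\bigr).$$
The trace changes the level only away from $p$, so it preserves integrality by the $q$-expansion principle. Now apply (8). ∎

**Lemma 8.** *Let $K/\mathbb Q$ be abelian with group $G$ and unramified at $p$. Let $\mathcal M$ be an $\mathcal O[G]$-lattice whose characters, counted with multiplicity, are $\theta_1,\dots,\theta_r$. Then*
$$\operatorname{char}\mathrm{Sel}(\mathbb Q_\infty,A\otimes\mathcal M)^\vee=\prod_i\operatorname{char}\mathrm{Sel}(\mathbb Q_\infty,A\otimes\theta_i)^\vee.$$
*In particular, $\operatorname{char}X(f/K\mathbb Q_\infty)=\prod_{\theta\in\widehat G}\operatorname{char}X(f_\theta)$.*

*Proof.* Embed $\mathcal M$ in $\bigoplus_i\mathcal O(\theta_i)$ with finite cokernel $Z$. The resulting isogeny $A\otimes\mathcal M\to\bigoplus_iA\otimes\theta_i$ has kernel $T\otimes Z$. The dual Selmer groups are torsion by Theorem K, and their characteristic ideals agree up to the $\mu$-invariant.

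By Perrin-Riou's isogeny formula [PR], the change in $\mu$ is the difference of two lengths. One is the length of an eigenspace of complex conjugation on the kernel. The other is the length of the ordinary part $T^+\otimes Z$. Both equal the length of $Z$, since $T^+$ has rank one and complex conjugation has eigenvalues $1$ and $-1$ on $T$.

The last assertion follows from Shapiro's lemma with $\mathcal M=\mathcal O[G]$. ∎

**Lemma 9.** *In Theorem W, suppose that $M/\mathbb Q$ is abelian and that $g$ is the base change of $f$. Then the image $\mathcal L_g\in\Lambda$ of $L_p(g/M)$ divides $\operatorname{char}X(f/M\mathbb Q_\infty)$.*

*Proof.* Put $J=M\mathbb Q_\infty$ and $\mathcal G=\operatorname{Gal}(M_\infty/J)$. By (Im), $A$ has no $G_{M_\infty}$-invariants. So $H^1(J,A)=H^1(M_\infty,A)^{\mathcal G}$. Primes of $J$ not above $p$ split completely in $M_\infty$.

There are finitely many primes $w$ of $J$ above $p$. Over both $J_w$ and $M_{\infty,w}$, the unramified $H^1$ of $A^-$ vanishes. Indeed, either the residue field is finite and Frobenius minus one is surjective on $A^-$, or the Galois group of the residue field has order prime to $p$. The discrepancy between the two local conditions is therefore bounded by
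$$H^1\bigl(\mathcal G_w,(A^-)^{G_{M_{\infty,w}}}\bigr).$$
This group is cofinitely generated over $\mathcal O$. It is killed by $\nu-1\neq0$, where $\nu$ is the scalar by which a Frobenius element of $G_{J_w}$ acts on $A^-$. So it is finite.

It follows that $X(g/M_\infty)\otimes_{\Lambda_M}\Lambda\to X(f/J)$ is surjective with finite kernel. The Fitting ideal of $X(g/M_\infty)$ lies in its characteristic ideal, hence in $(L_p(g/M))$. Fitting ideals commute with base change. The characteristic ideal of a torsion $\Lambda$-module is the smallest principal ideal containing its Fitting ideal, and the lemma follows. ∎

## 5. Proof of Theorem A

We compare the divisibilities of Kato and Wan, as in [SU] and [Wan]. The idea of controlling a ratio of periods by non-vanishing modulo $p$ appears in [TU].

**Step 1: choice of fields.** For each prime $\ell\mid2N_f$, Zsigmondy's theorem gives a prime $r_\ell$ modulo which $\ell$ has order $2(p-1)$. Necessarily $r_\ell\ne p$. Put
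$$m=N_f\prod_\ell r_\ell,\qquad F_0=\mathbb Q(\mu_m)^+.$$
Then $p$ is unramified in $F_0$, and the even character $\varepsilon$ is trivial on $G_{F_0}$. Each $\ell\mid2N_f$ has residue degree divisible by $p-1$ in $F_0$. In particular $[F_0:\mathbb Q]$ is even.

Choose an imaginary quadratic field $K_0$ in which all primes dividing $2pm$ split. Let $H_0$ be the group of Dirichlet characters of $F_0K_0$.

Apply Proposition 6 to the finitely many forms $f_\theta$ with $\theta\in H_0$. A finite intersection of large sets is infinite. So we can choose $n\geq4$, with $n-1$ greater than the $2$-adic valuation of $m$, such that for every $\theta\in H_0$ and every even primitive $\chi'$ modulo $2^n$,
$$L_p(f_{\theta\chi'})\in\Lambda^\times\quad\text{and}\quad f_{\theta\chi'}\text{ has trivial Euler factor at }2.\tag{9}$$

Put $F=F_0\,\mathbb Q(\mu_{2^{n-1}})^+$ and $M=FK_0$. Let $H$ be the group of characters of $M$. Fix an even primitive character $\chi$ modulo $2^n$. Its restriction to $G_F$ is quadratic and is ramified exactly above $2$. Every element of $H\chi$ is one of the characters $\theta\chi'$ in (9).

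**Step 2: Wan's hypotheses.** Let $g$ and $g_\chi$ be the base changes of $f$ and $f_\chi$ to $F$. Both have trivial central character, and their levels are divisible only by primes above $2N_f$.

The splitting conditions hold by the choice of $K_0$. The primes that ramify in $K_0$ are unramified in $F$, so $M/F$ is ramified above them. Hypothesis (H1) follows from (Im). Hypothesis (H2) follows from level lowering for Hilbert modular forms, due to Jarvis, Rajaei and Fujiwara [Fu]; see also [Ge]. For (H3), the primes above $2N_f$ have norm congruent to $1$ modulo $p$, and at all other primes the residual representation is unramified or ordinary.

So Theorem W applies to both $g$ and $g_\chi$. By (9), Lemma 7 applies as well.

**Step 3: the period ratio is integral.** Put
$$\mathcal P=\prod_{\theta\in H}L_p(f_\theta),\qquad \mathcal P'=\prod_{\theta\in H}L_p(f_{\theta\chi}).$$
Then $\mathcal P\ne0$, and $\mathcal P'$ is a unit by (9). Choose $\xi$ of large order with $\xi(\mathcal P)\ne0$, and put
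$$\kappa=C(M/F,\xi)\,\tau(\xi)^{-|H|}\prod_{\theta\in H}\Omega^+_{f_\theta}.$$
By Lemma 5, replacing each $f_\theta$ by $f_{\theta\chi}$ changes $\kappa$ only by a unit.

We have $L(g/M,\bar\xi,s)=\prod_{\theta\in H}L(f_\theta,\bar\xi,s)$, and similarly for $g_\chi$. So (6) and Theorem W(b) give
$$\xi(L_p(g/M))\sim\frac{\kappa}{\Omega_g}\,\xi(\mathcal P),\qquad \xi(L_p(g_\chi/M))\sim\frac{\kappa}{\Omega_{g_\chi}}\,\xi(\mathcal P').$$
In the second relation the left side is integral and $\xi(\mathcal P')$ is a unit. Hence $\kappa/\Omega_{g_\chi}$ is integral. By Lemma 7, so is $\kappa/\Omega_g$. The first relation now shows that
$$\xi(\mathcal L_g)/\xi(\mathcal P)\ \text{ is integral.}\tag{10}$$

**Step 4: conclusion.** Lemmas 8 and 9 and Theorem K give divisibilities in $\Lambda$:
$$\mathcal L_g\ \Big|\ \prod_{\theta\in H}\operatorname{char}X(f_\theta)\ \Big|\ \mathcal P.$$
Write $\mathcal P=U\mathcal L_g$ with $U\in\Lambda$. By (10), $\xi(U)$ is a unit. Since $\Lambda$ is local, $U$ is a unit.

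So each divisibility $\operatorname{char}X(f_\theta)\mid L_p(f_\theta)$ is an equality. The case $\theta=1$ is Theorem A. ∎

## 6. Applications

Let $E$ and $p$ be as in Theorem C. Since $p\ge5$, surjectivity modulo $p$ implies (Im). The periods $\Omega_f^\pm$ agree with the Néron periods $\Omega_E^\pm$ up to units [GV, §3].

**Proof of Theorem C(1).** At a good ordinary prime, the Selmer group of §4 is the classical Selmer group. Apply Theorem A to each $f_\theta$, and then Lemma 8. ∎

**Proof of Theorem C(2).** If $L(E/K,1)\ne0$, put $\mathcal M=\mathbb Z[G]$. Otherwise exactly one $\theta_0\in\widehat G$ has $L(f_{\theta_0},1)=0$. Vanishing is invariant under Galois conjugation of $\theta_0$ [Sh], so $\theta_0^2=1$. In that case put $\mathcal M=\ker(\theta_0:\mathbb Z[G]\to\mathbb Z)$.

Let $B=E\otimes\mathcal M$, and let $\Theta$ be the set of characters of $\mathcal M$. The Weil restriction of $E/K$ is $B$ in the first case. In the second case it is isogenous to $B\times E^{\theta_0}$. The $p$-part of the Birch–Swinnerton-Dyer formula is invariant under Weil restriction and isogeny [Mi], and it holds for $E^{\theta_0}$ by [BCS, Corollary 1.3.1]. It remains to prove it for $B$.

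The variety $B$ has good ordinary reduction at $p$, and $L(B,1)\ne0$. Its $p^\infty$-Selmer group is finite by [Ka]. By (Im), neither $B$ nor its dual has a rational point of order $p$. By Theorem A and Lemma 8, the characteristic series of $B$ is $\prod_{\theta\in\Theta}L_p(f_\theta)$. Schneider's Euler characteristic formula [Sc] therefore gives
$$\prod_{\theta\in\Theta}\mathbf 1(L_p(f_\theta))\sim|B(\mathbb F_p)|^2\,|\mathrm{Sha}(B)[p^\infty]|\prod_\ell c_\ell(B).$$
The set $\Theta$ is closed under inversion, and $|B(\mathbb F_p)|\sim\prod_{\theta\in\Theta}(1-\theta(p)\alpha^{-1})$. By (7) and Lemma 5, the left side is a unit times
$$|B(\mathbb F_p)|^2\,\frac{L(B,1)}{\prod_{\theta\in\Theta}\Omega_E^{\theta(-1)}}.$$

The denominator is the Néron period of $B$ up to a unit. Indeed, $B$ becomes a power of $E$ over $K$, and this isomorphism preserves Néron differentials above $p$ because $K$ is unramified there. Moreover,
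$$H_1(B(\mathbb C),\mathbb Z_{(p)})^+=\bigoplus_\pm H_1(E(\mathbb C),\mathbb Z_{(p)})^\pm\otimes\mathcal M^\pm.$$
Cancelling $|B(\mathbb F_p)|^2$ gives the formula for $B$. ∎

**Proof of Theorem C(3).** The conjecture asserts the equality of two invertible $\mathbb Z_p[G]$-lattices. Bullach and Burns [BB, §1] prove one inclusion whenever $p>3$, the image contains $\mathrm{SL}_2(\mathbb Z_p)$, the reduction at $p$ is potentially good, and $L(E/K,1)\neq0$. So the lattices differ by an element $x\in\mathbb Z_p[G]$, and we must show that $x$ is a unit.

Let $K'$ be the fixed field of the $p$-Sylow subgroup of $G$, and put $G'=\operatorname{Gal}(K'/\mathbb Q)$. The element $x$ is a unit if and only if its image in $\mathbb Z_p[G']$ is a unit. This holds if and only if the norm of that image to $\mathbb Z_p$ is a unit.

By functoriality of the conjecture [BF], the last condition is the Tamagawa number conjecture for $(h^1(E/K')(1),\mathbb Z_p)$. That is the $p$-part of the Birch–Swinnerton-Dyer formula for $E/K'$. Since $p$ is unramified in $K'$, part (2) applies. ∎

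**Proof of Corollary D.** Theorem A holds for $f$ and for its complex conjugate. By [Ka, §17.13], it gives Kato's main conjecture for $V_f(1)$ over $\mathbb Q_\infty$. By [Fo, Theorem 1.7], the conjecture at one modular point implies the universal conjecture and the conjecture at all modular points. ∎
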